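\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\sh}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
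\numberwithin{equation}{section}

\begin{document}

\title[Wild configurations and Dehn twists in divisors]{Wild configurations of Lagrangian spheres and\\ Artin groups of Dehn twists in divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider even-dimensional Lagrangian spheres in a closed symplectic manifold, intersecting according to a tree which is neither Dynkin nor extended Dynkin. We prove that their Dehn twists generate a copy of the Artin group of the tree in the symplectic mapping class group. No assumption is made on the manifold. The reason is that the $\Z/2$-graded Fukaya algebra of such a configuration is always formal.

We find such trees of vanishing spheres in all even-dimensional hypersurfaces of degree at least two in Grassmannians, except projective quadrics and cubic surfaces, which contain none. This strengthens Tonkonog's theorem that a single Dehn twist has infinite order, and removes its restrictions on the degree.
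\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction and main results}

\subsection{Overview}
Let $X$ be a closed symplectic manifold of real dimension $2n$. Unless stated otherwise, $n\ge2$ is even. A parametrised Lagrangian sphere $L\subset X$ has a Dehn twist $\tau_L$, and $\tau_L^8$ lies in the kernel of the forgetful map
$$\pi_0\Symp(X)\longrightarrow\pi_0\Diff(X),$$
see \cite{KRW}. Seidel showed that $\tau_L$ can have infinite order in $\pi_0\Symp(X)$ when $X$ is Calabi--Yau \cite{Sei00}, and order two when $X$ is a rational surface \cite{SeiL}. Tonkonog \cite{Ton} proved that the order is infinite for vanishing spheres in many divisors, including Fano ones. In this paper we determine the whole group generated by several twists, under a condition which involves only the intersection pattern of the spheres.

Let $\Gamma$ be a finite connected graph without loops or multiple edges, with vertex set $I$. We write $i\sim j$ for adjacent vertices. The Artin group $A_\Gamma$ has generators $\sigma_i$, $i\in I$, and relations
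$$\sigma_i\sigma_j\sigma_i=\sigma_j\sigma_i\sigma_j\quad(i\sim j),\qquad \sigma_i\sigma_j=\sigma_j\sigma_i\quad(i\not\sim j).$$
The graph is \emph{wild} if it is neither a Dynkin nor an extended Dynkin diagram. Equivalently, its adjacency matrix has an eigenvalue greater than $2$. The star with five leaves is an example.

\begin{definition}
A \emph{$\Gamma$-configuration} in $X$ is a collection of parametrised Lagrangian spheres $L_i$, $i\in I$, such that distinct $L_i,L_j$ meet transversely at one point if $i\sim j$, and are disjoint otherwise. We also require that the spheres can be oriented so that
\begin{equation}\label{eq:signs}
[L_i]\cdot[L_j]=-\tfrac12\,[L_i]\cdot[L_i]\qquad\text{for all } i\sim j.
\end{equation}
Since $[L_i]\cdot[L_i]=2(-1)^{n/2}$, this is automatic when $\Gamma$ is a tree.
\end{definition}

The twists around a $\Gamma$-configuration satisfy the above relations up to Hamiltonian isotopy \cite[Appendix~A]{Sei99}. So $\sigma_i\mapsto\tau_{L_i}$ defines a homomorphism
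$$\rho\colon A_\Gamma\to\Symp(X)/\Ham(X)\to\pi_0\Symp(X).$$

\begin{theorem}\label{th:main}
Let $X$ be any closed symplectic manifold of dimension $2n$, with $n\ge2$ even, and let $\Gamma$ be wild. For every $\Gamma$-configuration in $X$, the homomorphism $\rho$ is injective. More precisely, if $\beta\in A_\Gamma$ and $\rho(\beta)(L_j)$ is Lagrangian isotopic to $L_j$ for all $j$, then $\beta=1$.
\end{theorem}

The Artin group of a full subgraph embeds in $A_\Gamma$ \cite{vdL}. Hence any configuration which extends to a wild one also generates its Artin group.

\subsection{Artin groups of Dehn twists in divisors}
Let $X\subset Gr(k,m)$ be a smooth divisor in the linear system $|\cO(d)|$, where $\cO(1)$ is the Pl\"ucker bundle. By a vanishing sphere we mean the vanishing cycle of a generic nodal degeneration of $X$ within its linear system \cite[Definition~3.7]{Ton}. According to \cite[Theorem~1.2]{Ton}, the twist around such a sphere has infinite order in $\Symp(X)/\Ham(X)$ provided that $3\le d\le m$ or $d\ge k(m-k)+m-2$. The content of that theorem is in even complex dimension, since otherwise the twist has infinite order on homology.

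\begin{theorem}\label{th:grass}
Let $X\subset Gr(k,m)$ be a smooth divisor of degree $d\ge2$ and of even complex dimension $n\ge2$. Suppose $X$ is neither a quadric in a projective space nor a cubic surface. Then $X$ contains a $\Gamma$-configuration of vanishing spheres, where $\Gamma$ is a tree containing both a star with five leaves and a path with $d-1$ vertices. Their Dehn twists generate a subgroup of $\pi_0\Symp(X)$ isomorphic to $A_\Gamma$.
\end{theorem}

The two exceptions are necessary. Their primitive middle homology is a definite lattice, of type $A_1$ or $E_6$, while the intersection matrix of a wild configuration is indefinite.

\begin{corollary}\label{cor:kernel}
For $X$ as in Theorem~\ref{th:grass}, $\pi_0\Symp(X)$ contains the braid group on $d$ strands. The kernel of $\pi_0\Symp(X)\to\pi_0\Diff(X)$ contains the normal closure of the elements $\sigma_i^8$ in $A_\Gamma$, and in particular a non-abelian free group.
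\end{corollary}

\subsection{Outline of proof of Theorem~\ref{th:main}}
For a general $X$, the Fukaya algebra of the spheres $L_i$ is only $\Z/2$-graded, and it receives contributions from holomorphic polygons which leave any neighbourhood of the spheres. We do not try to count these. Instead we assign artificial degrees: $0$ to units, $1$ to intersection points and $2$ to top classes. Cyclic symmetry shows that the part of the $A_\infty$ structure which respects these degrees is the zigzag algebra of $\Gamma$. All other terms have lower degree. The only obstruction to removing them lies in the positive-degree part of the centre of the preprojective algebra of $\Gamma$, and this vanishes when $\Gamma$ is wild. So the Fukaya algebra is formal (Theorem~\ref{th:formal}).

Next we identify the sphere $\rho(\beta)(L_j)$ with the complex obtained by applying algebraic twists to $L_j$. By induction on the length of $\beta$, this needs Seidel's exact triangle only for two spheres meeting once. We obtain that case from an explicit family of small holomorphic triangles. Finally, these complexes determine $\beta$; we deduce this from a recent algebraic theorem of OpenAI \cite{OAI}.

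\subsection{An extension of Theorem~\ref{th:grass}}
The general result of \cite[Theorem~1.13]{Ton} concerns divisors in $|\cL^{\otimes d}|$, $d\ge3$. It assumes the $W^+$ condition on the divisor, and requires a suitable holomorphic involution of the ambient manifold. Neither is needed here.

\begin{theorem}\label{th:general}
Let $Y$ be a compact connected K\"ahler manifold of odd complex dimension $n+1\ge3$, let $\cL\to Y$ be very ample, and let $d\ge3$. Suppose $(Y,\cL,d)\ne(\P^3,\cO(1),3)$. Then the conclusions of Theorem~\ref{th:grass} and Corollary~\ref{cor:kernel} hold for every smooth divisor $X\in|\cL^{\otimes d}|$.
\end{theorem}

Any two vanishing spheres in $X$ are related by a symplectomorphism \cite[Lemma~3.8]{Ton}, so each of them belongs to such a configuration.

\subsection{Earlier work and limits of the results}
Khovanov and Seidel \cite{KS} proved that braid groups act faithfully on Milnor fibres of type $A$. The algebraic counterparts are due to Seidel and Thomas \cite{ST}, and to Brav and Thomas \cite{BT} in types $ADE$. Keating \cite{Kea} found free groups of Dehn twists in exact manifolds. The closest result for closed Fano manifolds that we know of is by Kim \cite{Kim}. It gives faithful actions for proper subdiagrams of Dynkin configurations in monotone Fukaya categories, under hypotheses which include an infinitesimal grading of the objects. Formality in $\Z$-graded 2-Calabi--Yau categories is known from \cite{VdB,Dav}, and Hochschild cohomology of zigzag algebras was applied to plumbings in \cite{EL}. The new point of Theorem~\ref{th:formal} is that wildness replaces the $\Z$-grading.

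Our proof uses two recent preprints: the construction of the cyclic Fukaya category in \cite{AFOOO}, and the theorem from \cite{OAI}. What we need from them is stated in Subsection~\ref{subsec:fuk} and in Theorem~\ref{th:frame}.

\begin{remark}
The wildness hypothesis cannot be dropped. Blowups of $\P^2$ in small balls of equal size contain arbitrarily long chains of spheres whose twists have order two \cite{LLW}. We do not decide whether every graph which is not wild has such a counterexample. For $n=1$ the analogue of Theorem~\ref{th:main} fails for all trees containing $E_6$ \cite{Waj}. We prove nothing for odd $n\ge3$, or for hyperplane sections of Grassmannians.
\end{remark}

\section{Zigzag algebras of wild graphs}\label{sec:alg}

In this section $\Gamma$ is wild and $\Lambda$ is a field containing $\C$. Later $\Lambda$ will be the Novikov field. Products are written in the order of paths.

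\subsection{Hochschild cohomology}
Choose signs $\epsilon_{ij}=-\epsilon_{ji}$ for $i\sim j$. The \emph{zigzag algebra} $Z=Z_0\oplus Z_1\oplus Z_2$ has a basis consisting of orthogonal idempotents $e_i$ of degree $0$, arrows $a_{ij}\in e_iZe_j$ of degree $1$ for $i\sim j$, and elements $x_i\in e_iZe_i$ of degree $2$. The only non-zero products of basis elements of positive degree are
\begin{equation}\label{eq:zigzag}
a_{ij}a_{ji}=\epsilon_{ij}x_i.
\end{equation}
Put $R=Z_0$ and $Z_+=Z_1\oplus Z_2$. The quadratic dual of $Z$ is the \emph{preprojective algebra} $\Pi$. It is the path algebra on arrows $y_{ij}$, $i\sim j$, modulo the relations $\sum_j\epsilon_{ij}y_{ij}y_{ji}=0$ for $i\in I$. We use two known facts.
\begin{enumerate}
\item[(P1)] Since $\Gamma$ is not Dynkin, $\Pi$ and $Z$ are Koszul \cite{EE}. Thus $\Tor_r^Z(R,R)$ is concentrated in internal degree $r$, and is dual to the degree $r$ part $\Pi_r$.
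\item[(P2)] Since $\Gamma$ is wild, the centre of $\Pi$ consists of scalars \cite[Proposition~8.2.2]{CBEG}.
\end{enumerate}

Let $CC^{r,s}$ be the space of $R$-bimodule maps $Z_+^{\otimes_R r}\to Z$ of degree $s$. The Hochschild differential $\delta\colon CC^{r,s}\to CC^{r+1,s}$ of the graded algebra $Z$ is
\begin{multline}\label{eq:hoch}
(\delta g)(u_0,\dots,u_r)=(-1)^{s|u_0|}u_0\,g(u_1,\dots,u_r)\\
+\sum_{l=1}^r(-1)^lg(\dots,u_{l-1}u_l,\dots)+(-1)^{r+1}g(u_0,\dots,u_{r-1})\,u_r.
\end{multline}
Denote its cohomology by $HH^{r,s}$.

\begin{lemma}\label{lem:hh}
If $r\ge1$ and $r+s\le0$, then $HH^{r,s}=0$.
\end{lemma}

\begin{proof}
Fix $s$, and filter $CC^{*,s}$ by the subcomplexes of cochains with values in $Z_{\ge c}$, for $c=0,1,2$. The first and last terms of \eqref{eq:hoch} vanish on the associated graded complex. So the cohomology of its $c$th piece consists of the $R$-bimodule maps $\Tor^Z_r(R,R)\to Z_c$ of degree $s$. By (P1), this is zero unless $r+s=c$. It follows that $HH^{r,s}=0$ for $r+s<0$, and that $HH^{r,-r}$ is the kernel of the connecting map
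$$\bigoplus_i e_i\Pi_re_i\longrightarrow\bigoplus_{i\sim j}e_i\Pi_{r+1}e_j.$$
This map comes from the first and last terms of \eqref{eq:hoch}, with $s=-r$ and $|u_0|=1$. It sends $p$ to $(-1)^r(y_{ij}p-py_{ij})_{i\sim j}$. Its kernel is the degree $r$ part of the centre of $\Pi$, which is zero by (P2).
\end{proof}

\subsection{Formality without a grading}
Recall that an $A_\infty$ category is \emph{cyclic} if it has a non-degenerate graded symmetric pairing between $\hom(K,K')$ and $\hom(K',K)$, such that $\langle\mu^k(u_1,\dots,u_k),u_0\rangle$ is invariant under cyclic permutations, with Koszul signs. Our pairings are even.

\begin{theorem}\label{th:formal}
Let $\cA$ be a $\Z/2$-graded, strictly unital, cyclic $A_\infty$ category over $\Lambda$, without curvature, with objects $L_i$ indexed by the vertices of a wild graph. Assume that:
\begin{enumerate}
\item $\hom(L_i,L_i)$ is even and two-dimensional, and its unit satisfies $\langle e_i,e_i\rangle=0$;
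\item for $i\neq j$, $\hom(L_i,L_j)$ is odd and one-dimensional if $i\sim j$, and zero otherwise.
\end{enumerate}
Then $\cA$ is $A_\infty$-isomorphic, by the identity on objects, to $Z$ with its grading reduced mod $2$ and with no higher products.
\end{theorem}

\begin{proof}
We have $\mu^1=0$ by parity. Choose $x_i\in\hom(L_i,L_i)$ with $\langle x_i,e_i\rangle=1$, and generators $a_{ij}\in\hom(L_i,L_j)$. Give $e_i,a_{ij},x_i$ the degrees $0,1,2$, which lift their parities. Write
$$\mu^k=\sum_{w\in\Z}\mu^k_w,\qquad\text{where $\mu_w^k$ has degree }2-k-2w.$$
We call $w$ the weight. Weights add when operations are composed.

We first determine the terms of weight $w\le0$. By strict unitality, the only non-zero operations with a unit among the inputs are $\mu^2(e_i,\cdot)$ and $\mu^2(\cdot,e_i)$, which have weight $0$. Now let $u_1,\dots,u_k$ be basis elements of positive degree. Then $\mu_w^k(u_1,\dots,u_k)$ has degree at least $2-2w$, so it vanishes for $w<0$. For $w=0$ it can be non-zero only if all inputs are arrows and the output is a multiple of some $x_i$. Because $\langle e_i,e_i\rangle=0$, the coefficient of $x_i$ is
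$$\langle\mu^k(u_1,\dots,u_k),e_i\rangle=\pm\langle\mu^k(e_i,u_1,\dots,u_{k-1}),u_k\rangle.$$
This is zero for $k\ge3$. For $k=2$ it is, up to an overall sign, the pairing of two odd elements, which is non-degenerate and antisymmetric. After rescaling the arrows, the weight $0$ part of $\mu$ is therefore the algebra $Z$.

We now remove the terms of positive weight. Cyclicity is not used again. Let $w\ge1$, and suppose there are no terms of weights $1,\dots,w-1$. The weight $w$ part of the $A_\infty$ equations says that, after the usual change of signs, each
$$\mu_w^k\in CC^{k,\,2-k-2w},\qquad k\ge2,$$
is a Hochschild cocycle. Since $2-2w\le0$, Lemma~\ref{lem:hh} gives a primitive $g^{k-1}\in CC^{k-1,\,2-k-2w}$. Set $G^1=\mathrm{Id}+g^1$ and $G^r=g^r$ for $r\ge2$. The map $G^r$ has parity $1-r$, and $G^1$ is invertible because $g^1$ lowers degree. So $G$ is a strictly unital $\Z/2$-graded formal diffeomorphism \cite[Section~1c]{SeiB}, equal to the identity plus terms of weight $w$. Transporting $\mu$ along $G$ leaves the terms of weight less than $w$ unchanged, and changes $\mu_w$ by the coboundary of $g$. With the appropriate sign of $g$, the new structure has no terms of weights $1,\dots,w$.

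A non-zero map $Z_+^{\otimes r}\to Z$ has degree at least $-2r$, whereas $g^r$ has degree $1-r-2w$. So for fixed $r$ we have $g^r=0$ once $w>(r+1)/2$. The composition of these formal diffeomorphisms over all $w$ therefore stabilises in each arity, and its limit is the required isomorphism.
\end{proof}

\subsection{Twist functors}
Let $\cK$ be the bounded homotopy category of finitely generated graded projective $Z$-modules. Put $P_i=Ze_i$, and let $P_i\sh k$ be its copy with generator in internal degree $k$. The twist functors
$$T_iE=\Cone\Big(\bigoplus_kP_i\sh k\otimes\Hom(P_i\sh k,E)\to E\Big)$$
are autoequivalences satisfying the relations of $A_\Gamma$ \cite{KS,HK}. Here $\Hom$ denotes the complex of maps of internal degree zero. We write $T_\beta$ for the functor associated with $\beta\in A_\Gamma$. The object $T_i^{\pm1}P_j$ is a shift of $P_j$ unless $i\sim j$, in which case
\begin{equation}\label{eq:algcone}
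T_iP_j=\Cone(P_i\sh1\to P_j),\qquad T_i^{-1}P_j=\Cone(P_j\to P_i\sh{-1})[-1],
\end{equation}
with both maps non-zero.

\begin{remark}\label{rem:signs}
The \emph{unsigned} zigzag algebra is defined by $a_{ij}a_{ji}=x_i$ in place of \eqref{eq:zigzag}. It gives the same category $\cK$ and the same twists. Indeed, multiply the map $a_{ij}\colon P_i\sh{k+1}\to P_j\sh k$ by $\epsilon_{ij}^k$, and the map $x_i\colon P_i\sh{k+2}\to P_i\sh k$ by $(-1)^k$. The rescaled maps satisfy the unsigned relations.
\end{remark}

Add to $\Gamma$ a vertex $f$ joined to every vertex in $I$, and let $\widehat Z$ be the unsigned zigzag algebra of the new graph. The twists $T_i$, $i\in I$, also act on complexes of graded projective $\widehat Z$-modules. The complexes built from the $P_i$, $i\in I$, form an invariant copy of $\cK$.

\begin{theorem}[\cite{OAI}]\label{th:frame}
If $\beta\in A_\Gamma$ and $T_\beta P_f$ is graded homotopy equivalent to $P_f$, then $\beta=1$.
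\end{theorem}

This is the identity $H(S,1)=A_X$ stated in \cite[Section~1.2]{OAI}, in the simply-laced case and with the subset $X$ empty. The algebra used there has one further vertex $o$, whose projective does not occur in $T_\beta P_f$. The complexes are defined over $\mathbb Q$, and their minimal models are preserved by field extension, so the choice of a field of characteristic zero is immaterial. We need a version without the vertex $f$.

\begin{proposition}\label{prop:detect}
Let $\Gamma$ be wild and $\beta\in A_\Gamma$. If $T_\beta P_j\simeq P_j\sh{k_j}[m_j]$ for all $j\in I$ and some integers $k_j,m_j$, then $\beta=1$.
\end{proposition}

\begin{proof}
We first show that $k_j=0$. The Grothendieck group of $\cK$ is free over $\Z[q^{\pm1}]$ on the classes $[P_j]$, and
$$[T_iP_j]=[P_j]-C_{ij}(q)[P_i],\qquad C(q)=(1+q^2)\,\mathrm{Id}+qM,$$
where $M$ is the adjacency matrix. By Perron--Frobenius, $M$ has an eigenvector $v$ with positive entries and eigenvalue $\lambda>2$. Specialise $q$ to a root $q_0$ of $1+q^2+\lambda q$, and note that $|q_0|\ne1$. Then $C(q_0)v=0$, so every twist fixes $v$. On the other hand, $T_\beta$ acts diagonally with entries $\pm q_0^{k_j}$. Hence all $k_j$ vanish.

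Let $E$ be a minimal complex of $\widehat Z$-modules equivalent to $T_\beta P_f$. Minimality means that all components of the differential are multiplications by elements of positive degree. Twists only add summands $P_i\sh k$ with $i\in I$, which we call ordinary. So $E$ consists of ordinary summands and one unshifted copy of $P_f$. For $j\in I$, taking morphisms of all bidegrees gives
$$H^*(e_jE)=\Hom^{*,*}(P_j,T_\beta P_f)=\Hom^{*,*}(P_j[-m_j],P_f).$$
This space is concentrated in internal degree $1$.

Suppose $E$ has ordinary summands, and take one, $P_i\sh k$, with $k$ smallest. Its generator is not a boundary, by minimality. Its differential can only have a component in $P_f$, and only if $k=1$. So if $k\ne1$, the generator gives a non-zero class in $H^*(e_iE)$ of internal degree $k$, which is impossible. Thus all ordinary summands have $k\ge1$.

Now take an ordinary summand $P_i\sh k$ with $k$ largest. No component of the differential enters it. Its element $x_i$ is a cycle, so it gives a non-zero class in $H^*(e_iE)$ of internal degree $k+2\ge3$. This is again impossible. Therefore $E=P_f$, and Theorem~\ref{th:frame} applies.
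\end{proof}

Regard $Z$ as a $\Z/2$-graded $A_\infty$ category. Collapsing the two gradings to their sum mod $2$ turns a complex $E\in\cK$ into a twisted complex $\overline E\in\Tw Z$. This operation takes cones to cones, and
\begin{equation}\label{eq:fold}
\Hom^*(\overline E,\overline F)=\bigoplus_{k,m}\Hom_\cK(E,F\sh k[m]),
\end{equation}
compatibly with composition up to signs. For twisted complexes, the symbol $\approx$ will mean isomorphism up to shift in the cohomology category.

\begin{corollary}\label{cor:detect}
If $\overline{T_\beta P_j}\approx\overline{P_j}$ for all $j\in I$, then $\beta=1$.
\end{corollary}

\begin{proof}
Decompose an isomorphism and its inverse according to \eqref{eq:fold}. The endomorphisms of $P_j$ of bidegree $(0,0)$ are scalars, so some pair of components composes to a non-zero multiple of the identity of $P_j$. Thus a shift of $P_j$ is a retract of $T_\beta P_j$ in $\cK$. The endomorphisms of $T_\beta P_j$ of bidegree $(0,0)$ are also scalars, so the retraction is an isomorphism. Now apply Proposition~\ref{prop:detect}.
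\end{proof}

\section{Lagrangian spheres and Dehn twists}\label{sec:floer}

\subsection{The Fukaya category}\label{subsec:fuk}
Let $\Lambda$ be the Novikov field over $\C$ with variable $T$, let $\Lambda_0$ be its valuation ring, and let $\Lambda_+\subset\Lambda_0$ be the maximal ideal. Take a finite collection of oriented Lagrangian spheres in $X$ in general position, meaning pairwise transverse and without triple points. We use the Fukaya category $\F$ of this collection constructed by Abouzaid, Fukaya, Oh, Ohta and Ono, with zero bulk and background classes. Lagrangian spheres are weakly unobstructed \cite[Corollary~3.8.18]{FOOO}. Ours have no odd cohomology, so the bounding cochain is zero and each sphere gives one object. We need the following properties.

\begin{enumerate}
\item[(F1)] \cite[Theorem~1.1]{AFOOO} $\F$ is a $\Z/2$-graded, strictly unital, cyclic, filtered $A_\infty$ category over $\Lambda_0$. The curvature of an object $K$ is a multiple $\lambda_Ke_K$ of the unit. We have $\hom(K,K)=H^*(K;\Lambda_0)$ with the Poincar\'e pairing. For $K\ne K'$, the module $\hom(K,K')$ is free on $K\cap K'$, and a point is even exactly when its intersection sign is the sign of $[K]\cdot[K]$.

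\item[(F2)] Up to quasi-isomorphism fixing the objects, $\F$ does not depend on the compatible almost complex structure $J$ or on the perturbations; see the discussion following \cite[Theorem~1.1]{AFOOO}. In particular, the full subcategory on a subcollection can be computed from that subcollection alone, using any $J$.

\item[(F3)] Let $K_0,\dots,K_{k-1}$ be distinct objects, $k\ge 2$. Put $K_k=K_0$, and take distinct points $p_l\in K_{l-1}\cap K_l$. Suppose the stable $J$-holomorphic polygons of least area $A$ with corners $p_1,\dots,p_k$ are all smooth and regular, and form a closed $(n-1)$-manifold. If their sides on $K_0$ sweep out $K_0$ with degree $\pm1$, then
$$\mu^k(p_1,\dots,p_k)\equiv\pm T^Ae_{K_0}\pmod{T^A\Lambda_+}.$$
\end{enumerate}

Property (F3) is the lowest-order term in the definition of $\mu^k$. The polygons with an extra marked point on the $K_0$-side form a space of dimension $n$, and pushing forward the function $1$ along its evaluation map gives the degree. Passing from differential forms to cohomology adds terms indexed by trees. Each of these contains a polygon with all the corners and at least one further non-constant disk, so it has area greater than $A$.

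From now on we extend scalars to $\Lambda$. On $\hom(K,K')$ one has $\mu^1\mu^1=\pm(\lambda_K-\lambda_{K'})$. So $\lambda_K=\lambda_{K'}$ whenever $\hom(K,K')$ is non-zero and concentrated in one parity. When all the $\lambda_K$ agree, the curvature cancels in the $A_\infty$ equations, and we discard it.

\subsection{Elementary pairs and triples}

\begin{definition}\label{def:elem}
Let $k=2$ or $3$. A cyclically ordered tuple $(K_0,\dots,K_{k-1})$ of Lagrangian spheres in general position is \emph{elementary} if:
\begin{itemize}
\item the spheres have exactly $k$ intersection points in total, $p_l\in K_{l-1}\cap K_l$;
\item for some $J$, the stable polygons of least area with corners $p_1,\dots,p_k$ are smooth and regular, and form a closed $(n-1)$-manifold;
\item their sides sweep out each $K_l$ with degree $\pm1$.
\end{itemize}
\end{definition}

This condition is open in the $C^\infty$ topology. To see this, keep $J$ and perturb the spheres. By Gromov compactness, all polygons whose area is at most slightly above the old minimum are close to the old minimal ones. By regularity, they form a diffeomorphic moduli space with nearby evaluation maps.

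\begin{lemma}\label{lem:elem}
Consider an elementary tuple inside a collection in general position, with arbitrary orientations. Its members have the same curvature. If $k=2$, then $K_0\approx K_1$. If $k=3$, then $K_2\approx\Cone(K_0\to K_1)$, the cone of the generator of $\hom(K_0,K_1)$.
\end{lemma}

\begin{proof}
By (F2), we may use the $J$ from Definition~\ref{def:elem}. By (F3), $\mu^k(p_1,\dots,p_k)$ and its cyclic permutations are invertible endomorphisms, with inverses given by geometric series. In particular they are non-zero and even.

If $k=2$, it follows that $p_1$ and $p_2$ have the same parity. So $\mu^1=0$, the curvatures agree, and $p_1$ is an isomorphism up to shift.

If $k=3$, the morphism spaces between different objects are one-dimensional, so again $\mu^1=0$ and the curvatures agree. Write $a,b,c$ for $p_1,p_2,p_3$. Since $\mu^3$ is odd, so is $|a|+|b|+|c|$. The space $\hom(K_0,K_2)$ has the parity of $c$, and hence $\mu^2(a,b)=0$. In the same way, $\mu^2(b,c)=\mu^2(c,a)=0$.

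Shift the objects so that $a$ and $b$ are even, and put $C=\Cone(a)$. Then $b$ and $c$ define closed even morphisms $C\to K_2$ and $K_2\to C$. The composition $K_2\to C\to K_2$ is $\pm\mu^3(c,a,b)$. The composition $C\to K_2\to C$ is triangular, because $\mu^2(b,c)=0$, and its diagonal entries are $\pm\mu^3(a,b,c)$ and $\pm\mu^3(b,c,a)$. Both compositions are therefore isomorphisms.
\end{proof}

\subsection{A local model}
We use the Milnor fibres and matching spheres of \cite[Section~6]{KS}. The computation below is a variant of Seidel's count of sections of the standard Lefschetz fibration \cite{Sei03}.

Let $P(z)=z^2-1$ if $k=2$, and $P(z)=z^3-z$ if $k=3$. Equip
$$W=\{(z,w)\in\C\times\C^n:\ w_1^2+\dots+w_n^2=P(z)\}$$
with the standard K\"ahler structure. An embedded path $\gamma$ between two roots of $P$, with no root in its interior, gives a Lagrangian sphere
$$S_\gamma=\{(z,\sqrt{P(z)}\,v):\ z\in\gamma,\ v\in S^{n-1}\subset\R^n\}.$$
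The \emph{core} of $W$ is the union of the spheres over the real segments between consecutive roots. It is one sphere if $k=2$, and two spheres meeting transversely once if $k=3$.

Let $\gamma$ be a circular arc from $-1$ to $1$, close to $[-1,1]$, in either the upper or the lower half-plane. Let $\Delta$ be the closed region between $\gamma$ and $[-1,1]$. We view it as a $k$-gon whose vertices are the roots of $P$. The spheres over its sides meet transversely, and only at the $k$ points $(z,0)$ over the vertices. Order them by the boundary orientation of $\Delta$.

\begin{lemma}\label{lem:model}
The stable holomorphic polygons in $W$ with these boundary conditions and corners are exactly the maps
$$u_v\colon\Delta\to W,\qquad u_v(z)=(z,\sqrt{P(z)}\,v),\qquad v\in S^{n-1},$$
for a fixed branch of the square root. They are regular, and sweep out each of the $k$ spheres with degree $\pm1$.
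\end{lemma}

\begin{proof}
On each component of a stable polygon, the function $z$ has degree $0$ over the complement of $\Delta$, and non-negative degree over the interior of $\Delta$. The latter degrees add up to the winding number of the boundary, which is $1$. On a component of degree $0$, the function $z$ is constant. Then $w$ has boundary values in a fixed complex multiple of $\R^n$, so it is constant too. By stability, a tree of constant components would have to carry two corners, but the corners are distinct points. So there is a single component, and $z$ maps it biholomorphically onto $\Delta$.

The polygon is thus the graph of a function $w(z)$. Put $v=w/\sqrt P$, which is holomorphic inside $\Delta$ and real on the sides. Let $\zeta$ be a half-plane coordinate centred at a vertex. The angles of $\Delta$ are at most $\pi$ and $w$ is bounded, so $v=O(|\zeta|^{-1/2})$. After Schwarz reflection the singularities of $v$ are removable, and hence $v$ is a real constant. The equation of $W$ gives $|v|=1$.

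By the $O(n)$-symmetry, it suffices to check regularity for $v=(1,0,\dots,0)$. Then $u_v$ lies in the curve $\{w_2=\dots=w_n=0\}$, and the linearised problem splits into $n$ problems of rank one. The tangential one is that of an embedded polygon with convex corners in a Riemann surface, which is regular and rigid \cite[Section~13b]{SeiB}. Each of the $n-1$ normal ones has kernel spanned by $\sqrt P$, by the argument above. A rank one Cauchy--Riemann operator on a disk with boundary punctures is injective or surjective, by \cite[Lemma~11.5]{SeiB} and duality. So the normal operators are surjective.

Finally, each point of one of the spheres, other than its two corners, lies on the boundary of exactly one $u_v$, exactly once. This gives the degree.
\end{proof}

\begin{proposition}\label{prop:local}
Let $K,K'\subset X$ be Lagrangian spheres.
\begin{enumerate}
\item If $K$ and $K'$ are Lagrangian isotopic, they are joined by a finite chain of spheres in which consecutive members form elementary pairs.
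\item If $K$ and $K'$ meet transversely at one point, there are spheres $K_\pm$ Lagrangian isotopic to $\tau_K^{\pm1}(K')$ such that $(K,K',K_+)$ and $(K',K,K_-)$ are elementary triples.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Lagrangian neighbourhood theorem and its version for plumbings, a neighbourhood of $K$, respectively of $K\cup K'$, is symplectomorphic to a neighbourhood of the core of $W$ with $k=2$, respectively $k=3$. Choose smaller neighbourhoods $U'\Subset U$ of the core, and a compatible $J$ on $X$ which equals the complex structure of $W$ on $U$. By the monotonicity lemma, there is $\hbar>0$ such that a connected $J$-holomorphic curve which has non-empty boundary in $U'$ and leaves $U$ has area at least $\hbar$.

As $\gamma$ approaches $[-1,1]$, the polygons $u_v$ and the sphere $S_\gamma$ approach the core, and the common area of the $u_v$ tends to zero. Choose $\gamma$ so that they lie in $U'$ and this area is less than $\hbar$. By Lemma~\ref{lem:model}, the $u_v$ are then exactly the stable polygons of least area in $X$. So the spheres over the sides of $\Delta$ form an elementary tuple in $X$.

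For $k=2$, this gives a sphere which forms an elementary pair with $K$, and by openness with every sphere near $K$. Covering a Lagrangian isotopy by finitely many such neighbourhoods proves (1).

For $k=3$, the upper and lower arcs give the two cyclic orders in (2). Deform $\gamma$ to the path which follows $[-1,1]$ except for a small detour around $0$. The sphere over this path is a Lagrangian surgery of $K$ and $K'$, and the two detours give the two surgeries. These are Lagrangian isotopic to $\tau_K(K')$ and $\tau_K^{-1}(K')$; see \cite[Appendix~A]{Sei99} and \cite[Section~6]{KS}.
\end{proof}

\begin{remark}
Which surgery corresponds to $\tau_K$ and which to $\tau_K^{-1}$ is a universal matter of orientation conventions. The opposite convention amounts to composing $\rho$ with the automorphism $\sigma_i\mapsto\sigma_i^{-1}$ of $A_\Gamma$, and does not affect Theorem~\ref{th:main}.
\end{remark}

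\subsection{Proof of Theorem~\ref{th:main}}
Choose the twists with small supports, so that $\tau_{L_i}(L_j)=L_j$ unless $i\sim j$. Write $\beta=\sigma_{i_1}^{\eta_1}\cdots\sigma_{i_m}^{\eta_m}$ with $\eta_t=\pm1$. Let $\beta_t$ be the product of the first $t$ letters, let $\phi_t$ be the corresponding product of twists, and put $K_{t,j}=\phi_t(L_j)$. With $i=i_t$, we have
$$K_{t,j}=\tau_{K_{t-1,i}}^{\eta_t}(K_{t-1,j}).$$
If $j\not\sim i$, this is the same submanifold as $K_{t-1,j}$. If $j\sim i$, then $K_{t-1,i}$ and $K_{t-1,j}$ meet transversely once. Assume that $K_{m,j}$ is Lagrangian isotopic to $L_j$ for every $j$.

Use Proposition~\ref{prop:local} to form a finite list consisting of:
\begin{itemize}
\item the spheres $K_{t,j}$, where $K_{t,j}$ and $K_{t-1,j}$ count as one entry if $j\not\sim i_t$;
\item for each $t$ and each $j\sim i_t$, the sphere $K_\pm$ of sign $\eta_t$ associated with the pair $(K_{t-1,i_t},K_{t-1,j})$, and a chain of elementary pairs from it to $K_{t,j}$;
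\item for each $j$, a chain of elementary pairs from $K_{m,j}$ to $L_j$.
\end{itemize}
Perturb the entries independently to put them in general position. If the perturbation is small, all the chosen tuples remain elementary, and the $L_j$ remain a $\Gamma$-configuration. Orient the $L_j$ as in \eqref{eq:signs}, and the other spheres arbitrarily.

Let $\F$ be the Fukaya category of this collection. Any two objects are linked through edges of $\Gamma$ and elementary tuples, so they have the same curvature, which we discard. By (F1) and \eqref{eq:signs}, the full subcategory on the $L_j$ satisfies the hypotheses of Theorem~\ref{th:formal}. So there is a fully faithful exact functor
$$\Phi\colon H^0\Tw Z\to H^0\Tw\F,\qquad\Phi(\overline{P_j})=L_j.$$

We claim that for all $t$ and $j$,
\begin{equation}\label{eq:claim}
K_{t,j}\approx\Phi\big(\overline{T_{\beta_t}P_j}\big).
\end{equation}
This holds for $t=0$. Assume it for $t-1$, and put $i=i_t$. If $j\not\sim i$, neither side changes up to shift. Suppose $j\sim i$ and $\eta_t=1$. By Lemma~\ref{lem:elem}, $K_{t,j}$ is, up to shift, the cone of a non-zero morphism from $K_{t-1,i}$ to $K_{t-1,j}$. Applying $T_{\beta_{t-1}}$ to \eqref{eq:algcone} and using the induction hypothesis, we see that the right-hand side of \eqref{eq:claim} is also such a cone. The space of these morphisms is one-dimensional, so the two cones are isomorphic. If $\eta_t=-1$, the same argument applies with the morphism reversed. This proves the claim.

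By Lemma~\ref{lem:elem}, the last group of chains gives $K_{m,j}\approx L_j$. Since $\Phi$ is fully faithful, \eqref{eq:claim} implies $\overline{T_\beta P_j}\approx\overline{P_j}$ for all $j$. Corollary~\ref{cor:detect} shows that $\beta=1$.\qed

\section{Constructing trees of vanishing spheres}\label{sec:trees}

\subsection{Sums of polynomials in one variable}
Call a real polynomial $p(x)$ \emph{admissible} if all its critical points are real and non-degenerate, it has at least one local minimum, and it takes the value $0$ at every local minimum and $1$ at every local maximum. We will use
$$x^2,\qquad c(x)=3x^2-2x^3,\qquad q(x)=2x^2-x^4,\qquad p_d(x)=\tfrac12\big(1+\cos(d\arccos x)\big).$$
The polynomial $c$ has one minimum and one maximum, and $q$ has one minimum between two maxima. The shifted Chebyshev polynomial $p_d$ has degree $d$ and $d-1$ critical points.

Put $N=n+1$, and let $f(x)=f_1(x_1)+\dots+f_N(x_N)$ be a sum of admissible polynomials. Define a graph $\Gamma_f$ whose vertices are the critical points of $f$ with values $0$ and $1$. Two vertices are adjacent if they differ in exactly one coordinate $x_r$, and their $r$th coordinates are consecutive critical points of $f_r$.

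\begin{lemma}\label{lem:affine}
Equip $\C^N$ with the standard K\"ahler form. Consider the vanishing cycles in $f^{-1}(\frac12)$ of the vertices of $\Gamma_f$, taken along the segments $[0,\frac12]$ and $[\frac12,1]$. Two of them meet transversely at one point if the vertices are adjacent, and are disjoint otherwise.
\end{lemma}

\begin{proof}
For a critical point $a$ of an admissible polynomial $p$, let $A(a)\subset\R$ be the interval around $a$ on which $|p-p(a)|\le\frac12$. Two different intervals of this kind meet only if the critical points are consecutive. In that case they share one endpoint, where $p=\frac12$.

For a minimum $a$, let $B(a)\subset\C$ be the component of $p^{-1}([-\frac12,0])$ through $a$. There are no critical values in $[-\frac12,0)$, so $B(a)$ is a smooth arc, and different minima give disjoint arcs. Complex conjugation exchanges the two halves of $B(a)$. So this arc meets $\R$ only at $a$, where it is tangent to $i\R$.

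Let $a=(a_l)$ be a critical point of $f$ with value $0$. Let $b=(b_l)$ be one with value $1$, so that exactly one coordinate $b_r$ is a maximum. Define
$$D_a=\Big\{x\in\prod_lA(a_l):f(x)\le\tfrac12\Big\},\qquad
D_b=\Big\{x\in A(b_r)\times\prod_{l\ne r}B(b_l):f(x)\ge\tfrac12\Big\}.$$
On each arc, the polynomial differs from its critical value by $\pm s^2$ for a smooth coordinate $s$. So $D_a$ and $D_b$ are smooth balls. They are Lagrangian, since they lie in products of arcs, and $f$ maps them onto the two segments. Hence they are the Lefschetz thimbles \cite[Section~16b]{SeiB}.

It follows from the description of the arcs that two thimbles over the same segment are disjoint. A point of $D_a\cap D_b$ must satisfy $x_l=a_l=b_l$ for $l\ne r$, and $x_r\in A(a_r)\cap A(b_r)$. There is exactly one such point if $a\sim b$, and none otherwise. At this point the tangent space to $f^{-1}(\frac12)$ is $\{dx_r=0\}=\C^n$, and the tangent spaces to the two spheres are $\R^n$ and $i\R^n$.
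\end{proof}

\subsection{From polynomials to divisors}

\begin{definition}
Let $\cM$ be a very ample line bundle on a compact connected K\"ahler manifold $Y$ of dimension $N$. We say that $\cM$ \emph{approximates} a polynomial $f$ if there are holomorphic coordinates $x_1,\dots,x_N$ centred at a point $y\in Y$, positive weights $w_l$, and sections $s$ and $s_t$ ($t>0$) of $\cM$ with $s(y)\ne0$, such that the functions
$$F_t(x)=\frac{s_t}{s}(t^{w_1}x_1,\dots,t^{w_N}x_N)$$
converge to $f$ uniformly on compact subsets of $\C^N$ as $t\to0$.
\end{definition}

\begin{proposition}\label{prop:div}
Let $f$ be a sum of admissible polynomials such that $\Gamma_f$ is a tree. If $\cM$ approximates $f$, then every smooth divisor in $|\cM|$ contains a $\Gamma_f$-configuration of vanishing spheres.
\end{proposition}

\begin{proof}
We first flatten the K\"ahler form $\omega$ near $y$. On a small coordinate ball, write $\omega=dd^c\psi$, where $\psi(y)=0$ and $\psi>0$ elsewhere. Choose $\delta>0$ such that $\psi>3\delta$ near the boundary of the ball, and put $V=\{\psi<\delta\}$. Let $h$ be any positive definite Hermitian form in the coordinates $x$. For small $\varepsilon>0$, a regularised maximum of $\psi$ and $\varepsilon h+2\delta$ equals $\psi$ near the boundary, and equals $\varepsilon h+2\delta$ on $V$. It defines a K\"ahler form $\omega'$ on $Y$, cohomologous to $\omega$ and equal to $\varepsilon\,dd^ch$ on $V$. Note that $V$ does not depend on $h$.

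Take a ball $B\subset\C^N$ containing the thimbles of Lemma~\ref{lem:affine} in its interior. Choose $t$ so small that the rescaled copy of $B$ lies in $V$, and $F_t$ is $C^\infty$-close to $f$ on $B$. Choose $h$ so that $\omega'$ pulls back to a multiple of the standard form on $B$. Since $\cM$ is very ample, we can perturb $s$ and $s_t$ slightly so that they span a Lefschetz pencil in which $X=\{s_t=\frac12s\}$ is smooth.

The function $F_t$ has a non-degenerate critical point near each vertex of $\Gamma_f$. Join its critical value to $\frac12$ by a path which is close to the corresponding segment and avoids the other critical values of the pencil. The thimbles over these paths are small perturbations of those of $f$, and stay in $B$. Their boundaries are vanishing spheres in $(X,\omega')$. They form a $\Gamma_f$-configuration, because the conclusion of Lemma~\ref{lem:affine} is an open condition.

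Moser's argument along the segment from $\omega'$ to $\omega$ carries this configuration to $(X,\omega)$. Vanishing cycles vary continuously with the K\"ahler form, so the resulting spheres are again vanishing. Parallel transport in $|\cM|$ then moves the configuration to any other smooth divisor.
\end{proof}

\section{Proofs of the theorems about Dehn twists in divisors}

\begin{proof}[Proof of Theorem~\ref{th:general}]
By Theorem~\ref{th:main} and Proposition~\ref{prop:div}, it suffices to show that $\cL^{\otimes d}$ approximates some $f$ for which $\Gamma_f$ is a tree containing a star with five leaves and a path with $d-1$ vertices. Such a tree is wild, since the star has eigenvalue $\sqrt5$.

At any point of $Y$ there are coordinates $x_l=\ell_l/\ell_0$, where the $\ell_l$ are sections of $\cL$. Take $s=\ell_0^d$. Every polynomial of degree at most $d$ in these coordinates is the ratio of a section of $\cL^{\otimes d}$ to $s$. So $\cL^{\otimes d}$ approximates every $f$ of degree at most $d$.

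If $d\ge4$, take
$$f=p_d(x_1)+q(x_2)+q(x_3)+x_4^2+\dots+x_N^2.$$
Then $\Gamma_f$ is a path with $d-1$ vertices, with four leaves attached at each vertex which corresponds to a minimum of $p_d$.

If $d=3$ and $N\ge5$, take
$$f=c(x_1)+\dots+c(x_5)+x_6^2+\dots+x_N^2.$$
Then $\Gamma_f$ is the star with five leaves.

It remains to treat $d=N=3$, where $Y$ is not embedded by $\cL$ as a linear space. We will approximate
$$f=q(x_1)+q(x_2)+c(x_3),$$
whose graph is again the star with five leaves. The dual defect of a smooth non-linear variety of dimension $N\ge2$ is at most $N-2$. This defect equals the corank of the Hessian of a generic tangent hyperplane section at its point of tangency; see \cite{Ein,Tev} for both facts. So for a suitable point $y$ there is a section $\ell$ of $\cL$ such that $g=\ell/\ell_0$ vanishes to second order at $y$, with quadratic part of rank at least $2$. After a linear change of coordinates, this quadratic part restricts to $x_1^2+ix_2^2$ on the plane $x_3=0$.

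Give $x_1,x_2,x_3$ the weights $3,3,4$. Then
$$(x_1^2-ix_2^2)\,g=x_1^4+x_2^4+(\text{terms of weight greater than }12).$$
The formula
$$s_t/s=2t^{-6}(x_1^2+x_2^2)-t^{-12}(x_1^2-ix_2^2)\,g+3t^{-8}x_3^2-2t^{-12}x_3^3$$
defines sections of $\cL^{\otimes3}$, and for these $F_t\to f$. The remaining assertions are covered by the proof of Corollary~\ref{cor:kernel} below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:grass}]
For $d\ge3$ this is a case of Theorem~\ref{th:general}, so let $d=2$. The dimension $k(m-k)$ is odd and the Grassmannian is not a projective space, so $k\ge3$ and $m-k\ge3$. On the big cell, which is the space of $k\times(m-k)$ matrices, the sections of $\cO(1)$ are the linear combinations of minors of all sizes.

Choose linear coordinates $x_1,\dots,x_N$ on the big cell such that the subspace $x_4=\dots=x_N=0$ consists of the matrices with upper left block
$$\begin{pmatrix}x_3&0&x_1\\0&x_3&x_2\\x_1&x_2&0\end{pmatrix}$$
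and with all other entries zero. Up to sign, the three principal $2\times2$ minors of this block give sections $g_1,g_2,g_3$ of $\cO(1)$ which restrict to $x_1^2,x_2^2,x_3^2$ on the subspace. Give $x_1,x_2,x_3$ weight $1$, and the other coordinates weight $2$. After rescaling, $t^{-2}g_l$ converges to $x_l^2$.

Consequently $\cO(2)$ approximates every polynomial of degree at most two in the quantities $x_1,\dots,x_N,x_1^2,x_2^2,x_3^2$. One such polynomial is
$$f=q(x_1)+q(x_2)+c(x_3)+x_4^2+\dots+x_N^2,$$
and its graph is the star with five leaves. Apply Proposition~\ref{prop:div} and Theorem~\ref{th:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
By \cite{vdL}, the path with $d-1$ vertices gives a braid group on $d$ strands in $A_\Gamma$, and each edge gives one on three strands. The elements $\rho(\sigma_i^8)$ are smoothly trivial \cite{KRW}, and so are their conjugates. For $i\sim j$, the standard homomorphism from the three-strand braid group to $SL_2(\Z)$ sends $\sigma_i^8$ and $\sigma_j^8$ to
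$\left(\begin{smallmatrix}1&8\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\-8&1\end{smallmatrix}\right)$.
These matrices generate a free group of rank two, and hence so do $\sigma_i^8$ and $\sigma_j^8$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFOOO} M.~Abouzaid, K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono. Quantum cohomology and split generation in Lagrangian Floer theory. arXiv:2606.12257, 2026.

\bibitem{BT} C.~Brav and H.~Thomas. Braid groups and Kleinian singularities. \emph{Math. Ann.} 351 (2011).

\bibitem{CBEG} W.~Crawley-Boevey, P.~Etingof and V.~Ginzburg. Noncommutative geometry and quiver algebras. \emph{Adv. Math.} 209 (2007).

\bibitem{Dav} B.~Davison. Purity and 2-Calabi--Yau categories. \emph{Invent. Math.} 238 (2024).

\bibitem{Ein} L.~Ein. Varieties with small dual varieties, I. \emph{Invent. Math.} 86 (1986).

\bibitem{EL} T.~Etg\"u and Y.~Lekili. Koszul duality patterns in Floer theory. \emph{Geom. Topol.} 21 (2017).

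\bibitem{EE} P.~Etingof and C.-H.~Eu. Koszulity and the Hilbert series of preprojective algebras. \emph{Math. Res. Lett.} 14 (2007).

\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono. \emph{Lagrangian intersection Floer theory: anomaly and obstruction}. AMS/IP, 2009.

\bibitem{HK} R.~S.~Huerfano and M.~Khovanov. A category for the adjoint representation. \emph{J. Algebra} 246 (2001).

\bibitem{Kea} A.~Keating. Dehn twists and free subgroups of symplectic mapping class groups. \emph{J. Topol.} 7 (2014).

\bibitem{KRW} A.~Keating and O.~Randal-Williams. On the order of Dehn twists. arXiv:2104.13154.

\bibitem{KS} M.~Khovanov and P.~Seidel. Quivers, Floer cohomology, and braid group actions. \emph{J. Amer. Math. Soc.} 15 (2002).

\bibitem{Kim} Y.~Kim. Calabi--Yau dimensions of monotone Fukaya summands from infinitesimal gradings. arXiv:2611.23163, 2026.

\bibitem{vdL} H.~van der Lek. \emph{The homotopy type of complex hyperplane complements}. Thesis, Nijmegen, 1983.

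\bibitem{LLW} J.~Li, T.-J.~Li and W.~Wu. Symplectic Torelli groups of rational surfaces. arXiv:2212.01873.

\bibitem{OAI} OpenAI. Parabolic intersections in Artin groups. Preprint, 23 September 2026, \texttt{github.com/openai/math}.

\bibitem{Sei99} P.~Seidel. Lagrangian two-spheres can be symplectically knotted. \emph{J. Differential Geom.} 52 (1999).

\bibitem{Sei00} P.~Seidel. Graded Lagrangian submanifolds. \emph{Bull. Soc. Math. France} 128 (2000).

\bibitem{Sei03} P.~Seidel. A long exact sequence for symplectic Floer cohomology. \emph{Topology} 42 (2003).

\bibitem{SeiB} P.~Seidel. \emph{Fukaya categories and Picard--Lefschetz theory}. European Mathematical Society, 2008.

\bibitem{SeiL} P.~Seidel. Lectures on four-dimensional Dehn twists. In \emph{Symplectic 4-manifolds and algebraic surfaces}, Lecture Notes in Math. 1938, Springer, 2008.

\bibitem{ST} P.~Seidel and R.~Thomas. Braid group actions on derived categories of coherent sheaves. \emph{Duke Math. J.} 108 (2001).

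\bibitem{Tev} E.~Tevelev. \emph{Projective duality and homogeneous spaces}. Springer, 2005.

\bibitem{Ton} D.~Tonkonog. Commuting symplectomorphisms and Dehn twists in divisors. \emph{Geom. Topol.} 19 (2015); arXiv:1405.4563.

\bibitem{VdB} M.~Van den Bergh. Calabi--Yau algebras and superpotentials. \emph{Selecta Math.} 21 (2015).

\bibitem{Waj} B.~Wajnryb. Artin groups and geometric monodromy. \emph{Invent. Math.} 138 (1999).

\end{thebibliography}

\end{document}
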